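\documentclass[11pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{conjecture}{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tW}{\widetilde W}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\pH}{{}^p\!H^0}
\newcommand{\sect}[1]{\bigskip\begin{center}\textsc{#1}\end{center}}
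\newcommand{\blk}[2]{\medskip\noindent\textbf{(#1) #2.}}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{\textbf{The monodromy conjecture for meromorphic germs in three variables}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\footnotesize\emph{\textbf{Abstract.---}
We attach to a meromorphic germ a $b$-function with compact supports. Its roots yield monodromy eigenvalues, and their multiplicities yield Jordan blocks. We prove that in at most three variables it clears the denominator of the topological zeta function, and that in $n$ variables it clears the poles of order at least $n-1$. In particular the monodromy conjecture of Gonz\'alez Villa and Lemahieu holds for all meromorphic germs in three variables.}}

\sect{0. Introduction}

The topological zeta function of a germ is a rational function computed from an embedded resolution. For a holomorphic germ, the monodromy conjecture says that each of its poles $s_0$ gives a monodromy eigenvalue $e^{2\pi i s_0}$. The strong form of the conjecture says that $s_0$ is a root of the Bernstein--Sato polynomial. Loeser settled the case of plane curves in \cite{Loe}. In three variables there are results for special classes, see for instance \cite{ACLM}, \cite{LVP} and \cite{BV}.

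The minimal model program has led to results in every dimension. For a polynomial in $n$ variables, Nicaise and Xu treated the poles of order $n$ in \cite{NX}, and Esterov showed in \cite{Es} that the poles of order $n-1$ are Bernstein--Sato roots. Budur, Shi and Zuo obtained a root from every boundary divisor of the log canonical model in \cite{BSZ}.

For a meromorphic germ $f=P/Q$, the Milnor fibre and its monodromy are due to Gusein-Zade, Luengo and Melle-Hern\'andez \cite{GLM}. Gonz\'alez Villa and Lemahieu defined the topological zeta function of $f$ in \cite{GVL}. They stated the monodromy conjecture for it in all dimensions and proved it in two variables. Bernstein--Sato polynomials of $f$ appeared later, in \cite{Tak} and \cite{AGLN}. The related strong conjecture for tuples of plane curves was proved by Tan in \cite{Tan}.

In this article we prove the conjecture of \cite{GVL} for every meromorphic germ in three variables, with a stronger conclusion. We introduce a polynomial $b^!_f(s)$ and show that a pole of order $m$ is a root of $b^!_f$ of multiplicity at least $m$. The pole then gives a Jordan block of size at least $m$ on the nearby cycles, and poles that differ by an integer contribute separately. The same holds in $n$ variables when $m\geq n-1$. We do not settle the poles of lower order for $n\geq4$.

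A denominator causes the following difficulty. For $s_0<0$ the form $f^{s_0}dx$ vanishes along $\{Q=0\}$ and along the dicritical components. Its residues may then be detected only by cycles with boundary on these divisors. This is why $b^!_f$ is defined with compact supports.

Several of our tools come from the holomorphic case. Finding roots from periods of residue forms goes back to \cite{Mal} and \cite{Loe}. Following a stratum through a minimal model program is the method of \cite{NX} and \cite{Es}. Vanishing theorems for a logarithmic complex are used in \cite{BSZ} to show that a residue form is not exact. The link between vanishing of cohomology and vanishing of residues of zeta functions was proposed in \cite{DJ} and studied on surfaces in \cite{Ve2}.

In Section 1 we define $b^!_f$ and relate it to the monodromy. In Section 2 we pass to a minimal model. Section 3 shows that curves and surfaces with an exact residue form do not contribute to a pole. Section 4 produces roots of $b^!_f$ from the other strata and from the singular points of the model. The main theorem is proved in Section 5.

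\sect{1. Monodromy and a $b$-function for meromorphic germs}

Let $X$ be a ball around $0\in\C^n$, $n\geq2$, which we shrink whenever needed. Let $f=P/Q$ be nonconstant, with $P(0)=0$. We allow $Q$ to be a unit. Put $H=\{PQ=0\}$, $U=X\setminus H$ and $\omega=dx_1\wedge\cdots\wedge dx_n$.

By an \emph{embedded resolution} we mean a projective morphism $\sigma:\tY\to X$ from a manifold, which is an isomorphism over $U$, such that $E=\sigma^{-1}(H)=\bigcup E_i$ has simple normal crossings and $f$ extends to a map $\tY\to\PP^1$. For a prime divisor $E_i$ on any model of $X$ we write
\[N_i=\ord_{E_i}f,\qquad \nu_i=1+\ord_{E_i}\omega,\qquad a_i(s)=N_is+\nu_i .\]

The \emph{Milnor fibre} $M_x$ at $x\in P^{-1}\{0\}$ is the intersection of a small ball around $x$ with $\{z\in U\mid f(z)=c\}$, for $0<|c|\ll1$. Let $\gamma:U\to X\times\C$ be the graph of $f$, and let $t$ be the coordinate on $\C$. The stalk of the nearby cycle complex $\psi_tR\gamma_*\C_U$ at $x$ computes $H^*(M_x,\C)$ with its monodromy \cite{NT}. We denote by $\cP_\lambda$ the generalized $\lambda$-eigenspace of the perverse sheaf $\psi_tR\gamma_*\C_U[n-1]$, and by $\mathsf N$ the logarithm of the unipotent part of the monodromy. Thus $\cP_\lambda\neq0$ near $0$ if and only if $\lambda$ is a monodromy eigenvalue at points of $P^{-1}\{0\}$ in every neighbourhood of $0$.

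We work with right $\cD$-modules, so that top forms are sections. The letter $s$ denotes the operator that is written $-\partial_tt$ on left modules. The $V$-filtration along $t=0$ is indexed so that $s+\alpha$ is nilpotent on $\gr_V^\alpha$.

Let $\cM=\gamma_!\Omega^n_U$ be the regular holonomic module on $X\times\C$ corresponding to $\gamma_!\C_U[n]$. It has a canonical section $\delta$. Indeed, the $!$-extension of $\Omega^n_U$ to $\tY$ is $\Omega^n_{\tY}\otimes_{\cD(-\log E)}\cD$. Hence $\sigma^*\omega$ defines a section $\delta'$ of the direct image $\cM'$ of this module under the graph of $f$ in $\tY\times\C$. We let $\delta$ be the image of $\delta'$ in $H^0(\sigma\times\mathrm{id})_+\cM'=\cM$. It does not depend on $\sigma$, being the unique extension of $\omega$ in the lowest piece of the Hodge filtration of $\cM$ \cite{Sa2}.

\begin{definition}
The \emph{$b$-function with compact supports} $b^!_f(s)$ is the monic polynomial $b$ of least degree such that $\delta\cdot b(s)\in\delta\cdot V^1\cD_{X\times\C}$ near $(0,0)$.
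\end{definition}

This polynomial exists because $\cM$ is holonomic. Near a point of $\tY$ where $f=0$, choose coordinates with $f=\prod x_i^{N_i}$. For $k\geq0$, the section $\delta't^k$ is a unit times a section $e$ that satisfies
\begin{equation}\label{euler}
e\cdot\bigl(x_i\partial_i+a_i(s+k)\bigr)=0\quad\text{for every $E_i=\{x_i=0\}$ through the point.}
\end{equation}
It follows that $\delta'$ lies in $V^{>0}$. So does $\delta$, since the $V$-filtration commutes with proper direct images. The roots of $b^!_f$ are therefore negative rational numbers.

\begin{remark}
\emph{The morphism $\gamma_!\to\gamma_*$ shows that Takeuchi's polynomial $b^{\mathrm{mero}}_{f,0}$ from \cite{Tak} divides $b^!_f$. If $Q$ is a unit, then $b^!_f$ is the usual Bernstein--Sato polynomial, because $V^{>0}$ depends only on the restriction of a module to $t\neq0$.}
\end{remark}

\begin{proposition}\label{mon}
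Let $s_1,\dots,s_l$ be distinct roots of $b^!_f$, of multiplicities $m_1,\dots,m_l$, with $e^{2\pi i s_j}=\lambda$ for all $j$. Then near $0$ the perverse sheaf $\cP_\lambda$ has an $\mathsf N$-stable filtration with $l$ distinct graded pieces such that $\mathsf N^{m_j-1}\neq0$ on the $j$-th of them.
\end{proposition}
\pf Put $\cN=\delta\cdot V^0\cD$. Then $b^!_f$ is the minimal polynomial of $s$ on $\cN/\cN t$, and the generalized eigenspace for $-\alpha$ is $\gr_V^\alpha\cN/\gr_V^\alpha(\cN t)$. For $\alpha>0$, multiplication by $t$ identifies $\gr_V^\alpha\cM$ with $\gr_V^{\alpha+1}\cM$ and carries $\gr_V^\alpha\cN$ onto $\gr_V^{\alpha+1}(\cN t)$. So the modules $\gr_V^\alpha\cN$ with $e^{-2\pi i\alpha}=\lambda$ form an increasing chain, whose successive quotients are these eigenspaces. By the theorem of Kashiwara and Malgrange, this gives the required filtration on the nearby cycles of $\gamma_!\C_U$. Verdier duality and complex conjugation transfer it to $\cP_\lambda$.
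\eop

\sect{2. Topological zeta function and minimal models}

Let $E_I^\circ$ be the set of points that lie on exactly the components $E_i$ with $i\in I$, and put
\begin{equation}\label{zeta}
Z(s)=\sum_I\chi\bigl(E_I^\circ\cap\sigma^{-1}\{0\}\bigr)\prod_{i\in I}\frac1{a_i(s)} .
\end{equation}
This is the version of the zeta function used in \cite{VZ}. It is a specialization of the two-variable topological zeta function of $(P,Q)$, so any log resolution of $H$ computes it.

\begin{definition}{\rm\cite{GVL}}
The \emph{topological zeta function} $Z_{top,f}(s)$ is the part of the sum {\rm(\ref{zeta})}, on an embedded resolution, in which $N_i>0$ for some $i\in I$.
\end{definition}

The terms of $Z_{top,f}$ have all $N_i\geq0$, and the remaining terms have all $N_i\leq0$. Hence the poles of $Z_{top,f}$ are the negative poles of $Z$, with the same orders. From now on we fix a rational number $s_0<0$ and write $a_i=a_i(s_0)$.

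\blk{1}{The model}
Start from a projective log resolution of $H$ that is an isomorphism over $U$. On every model let $D=\sum D_i$ be the reduced preimage of $H$, and put
\[A=\sum a_iD_i=\Div(f^{s_0}\omega)+D\ \sim_\Q\ K+D .\]
For small $\eta>0$ the boundary $D-\eta\Div(PQ)$ is klt. So we can run a $(K+D)$-minimal model program with scaling over $X$, and it terminates (\cite{BCHM}, and \cite{Fu} for analytic spaces). The result is a projective morphism $\pi:Y\to X$, an isomorphism over $U$, such that $(Y,D)$ is dlt, all $D_i$ are $\Q$-Cartier and $A$ is $\pi$-nef. By the basepoint-free theorem, $A$ is $\pi$-semiample.

A \emph{stratum} is an irreducible component of an intersection of some of the $D_i$. We may assume that all strata meet the fibre over $0$. We use the standard facts on dlt pairs from \cite{KM} and \cite[Chapter 4]{Ko2}. In particular a stratum $W$ is normal, and $(K+D)|_W=K_W+\Delta_W$ for a dlt boundary $\Delta_W$ with coefficients in $\{1\}\cup\{1-1/k\mid k\geq1\}$. The divisor $\lfloor\Delta_W\rfloor$ is cut out by the $D_i$ that do not contain $W$.

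\begin{definition}
A stratum $W$ is \emph{critical} if $a_i=0$ for all $D_i\supset W$. Its \emph{residue form} $\omega_W$ is the iterated Poincar\'e residue of $f^{s_0}\omega$ along $W$.
\end{definition}

The residue form is a multivalued top form with finite monodromy, and its divisor is $A|_W-\Delta_W$. Its \emph{exponent} along a prime divisor $C$ over $W$ is $\alpha_C=1+\ord_C\omega_W$.

\blk{2}{Poles of high order}
The next argument is in the spirit of \cite{NX} and of the corner theorem of \cite{Es}.

\begin{lemma}\label{high}
Suppose that $s_0$ is a pole of $Z$ of order at least $n-1$. Then $Y$ has a critical stratum of one of the following kinds:
\begin{enumerate}
\item a point;
\item a curve that is not contracted by $\pi$;
\item a compact curve with $\chi(W)+\sum_{p\in W}(1/\alpha_p-1)\neq0$, all $\alpha_p$ being nonzero.
\end{enumerate}
If the order is $n$, then the first kind occurs.
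\end{lemma}
\pf By (\ref{zeta}), such a stratum $W$ exists on the initial log resolution. The three conditions depend only on $\omega_W$ and on the map $W\to X$. So it suffices to show that $W$ never lies in the exceptional locus of a contraction $c$ of the program.

Suppose that it does. A general point $w\in W$ lies outside the support of $A$, and it lies on a contracted curve $C$. Since $A\cdot C<0$, the fibre of $c$ through $w$ meets some $D_k$ with $a_k<0$. We now use the Koll\'ar--Shokurov connectedness theorem \cite[Theorem 5.48]{KM}. After lowering the other coefficients of $D$ slightly, it shows that one component of $D$, or the union of two, has connected intersection with each fibre of $c$. By adjunction and induction on the codimension of $W$, the fibre through $w$ meets $W\cap D_k$.

This is impossible if $W$ is a point. If $W$ is a curve, then $W\cap D_k$ is finite, so $c$ contracts $W$. Hence $W$ is compact and $\deg(K_W+\Delta_W)<0$. As $\Delta_W$ contains a point with coefficient $1$, we have $W=\PP^1$, and $\Delta_W$ contains at most one more point. The exponents are then $\alpha,-\alpha,1,1,\dots$, and the sum in the third condition is zero. This is a contradiction.
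\eop

\blk{3}{Local structure in dimension three}
Let $n=3$. For $y\in\pi^{-1}\{0\}$, define $Z_y(s)$ by (\ref{zeta}) on a log resolution of $(Y,D)$, with the fibre over $y$ in place of $\sigma^{-1}\{0\}$. Then $Z=\int_{\pi^{-1}\{0\}}Z_y\,d\chi$.

\begin{lemma}\label{local}
Let $D_1,\dots,D_k$ be the components of $D$ through $y$. The germ $(Y,y)$ is the quotient of a germ $\widehat Y$ by a finite abelian group $G$ that acts freely outside the preimage $\widehat D$ of $D$, with the following properties.
\begin{enumerate}
\item If $k\geq2$, then $(\widehat Y,\widehat D)$ has simple normal crossings and $Z_y=|G|/\prod_{i\leq k}a_i(s)$. If moreover $k=3$, or if $k=2$ and $y$ is not in the support of $\Delta_{D_1\cap D_2}$, then $G$ is trivial.
\item If $k=1$, then $\widehat D$ is a Cartier divisor that is smooth or has a Du Val singularity.
\end{enumerate}
\end{lemma}
\pf For $k=3$ the pair $(Y,D)$ has simple normal crossings at $y$. Otherwise take the abelian cover, \'etale in codimension one, on which $K_Y$ and the $D_i$ become Cartier. By purity it is \'etale over the smooth locus of $Y$, and $(\widehat Y,\widehat D)$ is dlt.

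If $k=1$, then $\widehat D$ is a Gorenstein klt surface. If $k=2$, the two Cartier divisors cut out a smooth curve, so their equations are part of a coordinate system. The group $G$ acts faithfully on this curve, and $y$ has coefficient $1-1/|G|$ in $\Delta_{D_1\cap D_2}$. The value of $Z_y$ is the usual one for a simplicial toric singularity.
\eop

\begin{example}
\emph{For $f=(x^8+y^8+z^8)/x^2$ we can take for $Y$ the blow-up of the origin, and
\[Z(s)=\frac1{6s+3}\Bigl(49-\frac{48}{s+1}-\frac6{1-2s}+\frac8{(s+1)(1-2s)}\Bigr).\]
The exceptional plane is critical for the pole $s_0=-1/2$. Its residue form has exponent $1/2$ along the octic curve and exponent $2$ along the line $x=0$. The complex of the next section computes cohomology relative to this line.}\hfill$\square$
\end{example}

\sect{3. Some facts about residue forms on curves and surfaces}

\blk{1}{A logarithmic complex}
We fix an embedded resolution $\sigma=\pi\circ\rho:\tY\to Y\to X$. We choose it to be an isomorphism over the simple normal crossing points of $(Y,D)$ outside the support of $A$, and such that the supports $B_+$ and $B_-$ of the positive and negative parts of
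\[B=\rho^*A=\sum b_iE_i\]
are disjoint. The log discrepancy of $E_i$ for $(Y,D)$ is $a_i-b_i$, and $b_i=\ord_{E_i}(\sum\nu_jD_j)+s_0N_i$. Hence
\begin{equation}\label{signs}
a_i\geq b_i\ \text{ for all } i,\qquad\text{and}\qquad b_i>0\ \text{ whenever } N_i\leq0 .
\end{equation}

Let $W$ be a critical stratum of $Y$ and $\tW\subset\tY$ its strict transform. The $E_i$ not containing $\tW$ cut out a divisor $\Sigma$ on $\tW$, and we write $B|_{\tW}=\sum_{C\subset\Sigma}b_CC$. The form $\omega_W$ is a meromorphic form times a root $\tau$ of a meromorphic function. Let $\cL$ be the line bundle of the multivalued functions $g\tau$, with $g$ meromorphic, that have order at least $b_C$ along each $C\subset\Sigma$ and are holomorphic elsewhere. With braces denoting fractional parts, we have
\begin{equation}\label{lattice}
\cL^{-1}\ \sim_\Q\ B|_{\tW}+\sum_{C\subset\Sigma}\{\alpha_C-b_C\}\,C .
\end{equation}
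The exterior derivative makes $\Omega^\bullet_{\tW}(\log\Sigma)\otimes\cL$ into a complex. Since $\alpha_C\geq b_C$, the form $\omega_W$ is a section of its top term. The order of a generator of $\cL$ along $C$ lies in $[b_C,b_C+1)$, so if it is an integer, it is positive exactly when $b_C>0$. The complex therefore extends a local system on $\tW\setminus\Sigma$ by zero across $B_+$ and by the derived direct image across the rest of $\Sigma$ (see \cite[\S2]{EV}).

\begin{definition}
The critical stratum $W$ is \emph{exact} if the following two conditions hold.
\begin{enumerate}
\item[{\rm(E1)}] After shrinking $X$, the class of $\omega_W$ in $\mathbb H^{\dim W}(\tW,\Omega^\bullet(\log\Sigma)\otimes\cL)$ is zero.
\item[{\rm(E2)}] On a general fibre of $\tW\to\pi(W)$, the quotient of $\omega_W$ by a local volume form of $\pi(W)$ has zero class in the corresponding complex of that fibre.
\end{enumerate}
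\end{definition}

Condition (E2) fails when the general fibre is finite. We will use the following consequence of Deligne's theory \cite{De}, applied on a cyclic cover.
\begin{enumerate}
\item[(H)] On a projective manifold, a nonzero top form with finite monodromy whose exponents on a log resolution are all nonnegative is not the differential of a meromorphic form with the same monodromy.
\end{enumerate}

\blk{2}{Curves}

\begin{lemma}\label{curve}
Let $W$ be exact, and suppose that a component $F$ of a general fibre of $W\to\pi(W)$ is a curve. Then $F=\PP^1$, the divisor $\Delta_W|_F$ consists of two reduced points, and the exponents at these points are $\alpha$ and $-\alpha$ with $\alpha\neq0$.
\end{lemma}
\pf By (E2), the form on $F$ is $dg$ for a nonzero section $g$ of $\cL|_F$. Since $B\cdot F\geq0$, Relation (\ref{lattice}) forces $B\cdot F=0$ and $\alpha_p-b_p\in\mathbb Z$ for all $p$. So $\Delta_W|_F$ is reduced and $\deg(K_F+\Delta_W|_F)=0$. If $B|_F$ were the zero divisor, a power of $g$ would be holomorphic on $F$, and $dg$ would vanish. Hence $B|_F\neq0$, and the assertions follow.
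\eop

\blk{3}{The contribution of a surface}
Let $S$ be a smooth surface with a multivalued $2$-form, and let $\Sigma_S=\bigcup C_j$ be a simple normal crossing curve containing its divisor. For a constructible set $K$ with compact closure, put
\begin{equation}\label{esum}
e(K)=\sum_J\chi(C_J^\circ\cap K)\prod_{j\in J}\frac1{\alpha_j}.
\end{equation}
As long as no exponent is zero, this sum is invariant under blow-ups, also when the exponents are regarded as variables.

Following Veys \cite{Ve1}, \cite{Ve2}, we allow certain zero exponents. We call $\Sigma_S$ \emph{admissible} if each component $C$ with $\alpha_C=0$ is a compact rational curve that meets the other components in at most two points, and these components have nonzero exponents $\alpha_1,\alpha_2$. A missing neighbour counts as having exponent $1$. Adjunction gives $\alpha_1+\alpha_2=-C^2\alpha_C$. If the exponents vary subject to this relation, the terms of (\ref{esum}) on $C$ add up to
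\begin{equation}\label{zero}
\frac1{\alpha_C}\Bigl(\frac1{\alpha_1}+\frac1{\alpha_2}\Bigr)=-\frac{C^2}{\alpha_1\alpha_2}.
\end{equation}
We use the right hand side to define $e(K)$ whenever $K$ contains or avoids each such $C$. Then $e(K)$ is the limit of (\ref{esum}) along any deformation to nonzero exponents that respects these adjunction relations.

\begin{lemma}\label{fibre}
\begin{enumerate}
\item Let $C\subset\Sigma_S$ be a compact component with $\alpha_C=0$. Suppose that near $C$ there is a vector field $\theta$, tangent to $\Sigma_S$, such that the form is equal to its Lie derivative along $\theta$. Then $C$ satisfies the admissibility condition.
\item Let $S$ be a $\PP^1$-fibration over a curve. Suppose that $\Sigma_S$ is admissible and consists of full fibres and of two sections with nonzero exponents. Then $e(F)=0$ for every fibre $F$.
\end{enumerate}
\end{lemma}
\pf 1. The residue $\omega_C$ of the form along $C$ satisfies $L_\theta\omega_C=\omega_C$. So $\theta|_C\neq0$, and $\theta|_C$ vanishes wherever $C$ meets another component. If $C$ were elliptic, or if $\theta|_C$ had a double zero, then $\omega_C$ would be invariant under $\theta$. Hence $C=\PP^1$, and in a suitable coordinate $\theta|_C=\alpha^{-1}z\partial_z$ and $\omega_C=z^\alpha dz/z$, with $\alpha\neq0$.

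2. The two sections have exponents $\alpha$ and $-\alpha$. Multiply the form by $c^\eta$, where $c$ is a coordinate on the base vanishing at the image of $F$. For general $\eta$ we may compute (\ref{esum}) on any birational model over a small disc. Take a $\PP^1$-bundle in which the two sections are disjoint. There the sum is $(1/\alpha-1/\alpha)/(\beta+\eta)=0$, where $\beta+\eta$ is the exponent of the fibre. Now let $\eta$ tend to $0$.
\eop

\blk{4}{Exact surfaces}

\begin{proposition}\label{surface}
Let $n=3$ and let $W$ be an exact critical surface. Then $(W,\Delta_W)$ has a log resolution $S$, with an admissible curve $\Sigma_S$ for $\omega_W$, such that $e(S_0)=0$. Here $S_0\subset S$ is the preimage of $0\in X$.
\end{proposition}
\pf Suppose that $H^1(\cL)=0$ on the preimage in $\tW$ of an open subset of $W$. By (E1) we then have $\omega_W=d\eta$ there, with $\eta$ a section of $\Omega^1(\log\Sigma)\otimes\cL$. Define a vector field $\theta$ by $\iota_\theta\omega_W=\eta$. A component $C$ of $\Sigma$ that is not exceptional over $W$ lies in the support of $\Delta_W$, so $0\leq\alpha_C-b_C<1$. Thus $\omega_W$ generates $\Omega^2(\log\Sigma)\otimes\cL$ in codimension one on $W$. Consequently, on our open set,
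\begin{equation}\label{field}
\theta\text{ is holomorphic on $W$, it is tangent to $\Delta_W$, and } L_\theta\omega_W=\omega_W .
\end{equation}

Assume first that $W$ is compact. Let $p:W\to T$ be the contraction defined by the semiample divisor $A|_W$. If $A|_W=0$, then all exponents are nonnegative and (H) contradicts exactness. So $A|_W\neq0$.

\smallskip\noindent\emph{Case 1: $T$ is a curve and $A|_W$ is vertical.} We show that this cannot happen. We have $B|_{\tW}=p^*B_T$ for a $\Q$-divisor $B_T$ of positive degree. By (\ref{lattice}) and Koll\'ar's theorems \cite[Corollary 10.15]{Ko1}, the sheaves $R^jp_*(\Omega^2_{\tW}\otimes\cL^{-1})$ are locally free and have no higher cohomology. By duality $H^0(T,R^1p_*\cL)=0$, and so $H^1(\tW,\cL)=H^1(T,p_*\cL)$. Local sections of $p_*\cL$ are multivalued functions on $T$, because their powers are holomorphic on the general fibre.

By (E1), on a Zariski open cover we have $\omega_W=d\eta_i$ and $\eta_i-\eta_j=du_{ij}$, where $\eta_i$ is a section of $\Omega^1(\log\Sigma)\otimes\cL$ and $(u_{ij})$ is a cocycle in $\cL$. By the above we may assume that $u_{ij}=u_i-u_j$, where the $u_i$ are multivalued meromorphic functions on $T$. The forms $\eta_i-du_i$ glue to a meromorphic form $\eta$ with $d\eta=\omega_W$.

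Let $k$ be sufficiently divisible and let $h\neq0$ be a function on $T$ with $\Div h+kB_T\geq0$. Since $dh\wedge du_i=0$, we have
\[d(h^{1/k}\eta)=h^{1/k}\Bigl(\omega_W+\frac1k\frac{dh}h\wedge\eta_i\Bigr).\]
The right hand side has nonnegative exponents, so it vanishes by (H). Thus $k\omega_W=-d\log h\wedge\eta$ for every such $h$. Two non-proportional choices $h,h'$ give $d\log(h/h')\wedge\eta=0$. As $T$ is a curve, it follows that $d\log h\wedge\eta=0$. Hence $\omega_W=0$, which is absurd.

\smallskip\noindent\emph{Case 2: $T$ is a surface, or $T$ is a point and two components of $\lfloor\Delta_W\rfloor$ meet.} We claim that $H^1(\tW,\cL)=0$. If $T$ is a surface, this follows from (\ref{lattice}) and Kawamata--Viehweg vanishing.

If $T$ is a point, write $kA|_W=-\Div h$. The form $\Omega=h^{1/k}\omega_W$ has divisor $-\Delta_W$. Multiplication by $h^{1/k}$ identifies $\cL$ with a direct summand of the structure sheaf of the cyclic cover of $\tW$ on which $\Omega$ is single-valued. This cover has quotient singularities, so it suffices to see that it is rational. Because of the form of the coefficients of $\Delta_W$, it has a smooth model on which $-\Div\Omega$ is a reduced normal crossing anticanonical curve with a node. This model is birationally ruled, and by adjunction the curve contains a cycle of rational curves. Such a cycle cannot lie in a fibre of a ruling, so the model is rational. This proves the claim.

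We obtain a global vector field as in (\ref{field}). The connected algebraic group $\mathrm{Aut}^0(W,\Delta_W)$ thus acts on a power of $\omega_W$ through a nontrivial character. So it contains a subgroup $\C^*$ acting with nonzero weight. Take an equivariant log resolution $S$ on which the quotient map is a $\PP^1$-fibration, with the source and the sink as sections. Their exponents are nonzero, since the weight is nonzero. Every other invariant curve lies in a fibre. Let $\Sigma_S$ consist of the two sections and sufficiently many fibres. Lemma \ref{fibre} shows that $\Sigma_S$ is admissible and that $e(S)=0$.

\smallskip\noindent\emph{Case 3: all remaining cases, including non-compact $W$.} We claim that there is a $\PP^1$-fibration $q:W\to T'$ over a curve such that $A|_W$ is $\Q$-principal locally over $T'$, and such that the horizontal part of $\Delta_W$ consists of two sections with exponents $\pm\alpha\neq0$.

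If $W$ is not compact, then $\pi(W)$ is a curve by (E2). We take the Stein factorization of $\pi|_W$, and use Lemma \ref{curve} and the semiampleness of $A$. If $W$ is compact and $T$ is a curve, then $A$ restricts to a nonzero divisor of degree zero on a general fibre of $p$, and we take $q=p$.

Finally let $T$ be a point. Then $A|_W$ has coefficients of both signs, so $\lfloor\Delta_W\rfloor$ has at least two components, and they are pairwise disjoint. Run the minimal model program for $K_W+\Delta_W-\lfloor\Delta_W\rfloor\equiv-\lfloor\Delta_W\rfloor$. None of these components is contracted, and by the connectedness theorem they remain disjoint. So the program ends with a $\PP^1$-fibration in which all of them are horizontal. As $\Delta_W$ has degree $2$ on a general fibre, the claim follows.

Over a small disc in $T'$ define $\Omega$ as in Case 2. It induces $dz/z$ on the general fibre, so the general fibre of the associated cyclic cover is a disjoint union of projective lines. The structure sheaf of this cover has no $H^1$, and so $H^1(\cL)=0$ over the disc. We get a vector field as in (\ref{field}) near each fibre. Its flow preserves the fibration. It therefore preserves each of the finitely many fibres near which $(W,\Delta_W)$ is not a $\PP^1$-bundle with two disjoint sections. Let $S$ be the minimal log resolution of the union of $\Delta_W$ and these fibres. The vector fields lift to $S$, and Lemma \ref{fibre} applies. Since $S_0$ is a union of fibres, $e(S_0)=0$.
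\eop

\sect{4. Roots of the $b$-function}

\blk{1}{Roots from critical strata}

\begin{proposition}\label{strata}
Let $W$ be a critical stratum of $Y$ of codimension $m$, and assume that $m=1$ or $\dim W\leq1$. If $(s-s_0)^m$ does not divide $b^!_f(s)$, then $W$ is exact.
\end{proposition}
\pf We pass freely between regular holonomic modules and perverse sheaves. Put $\varepsilon=s-s_0$ and $\psi=\gr_V^{-s_0}\cM'$. This module on $\tY$ is supported on $\{f=0\}$, and $H^0\sigma_+\psi=\gr_V^{-s_0}\cM$.

\smallskip\noindent\emph{Step 1: a proper map.} Choose functions $h_1,\dots,h_M$ that generate $\mathcal O(kB)$, for a sufficiently divisible $k$. Outside $B_+$ they are holomorphic, with common zero set $B_-$, and $\max|h_j|$ tends to infinity at $B_+$. By (\ref{signs}), the function $f$ is holomorphic outside $B_+$ and vanishes on $B_-$. Hence
\[\varphi=(\sigma,f,h_1,\dots,h_M):\ \tY\setminus B_+\longrightarrow X\times\C^{M+1}\]
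is projective, it embeds $U$, and $\varphi^{-1}(X\times0)=B_-$.

Let $\mathrm{pr}$ be the projection to $X$. It is a Stein morphism, so $R\mathrm{pr}_!$ is left exact for the perverse $t$-structure \cite[Proposition 10.3.17]{KS}. The constructibility needed here holds for all complexes below, because $\varphi$ extends to a map $\tY\to X\times\PP^1\times\PP^M$.

\smallskip\noindent\emph{Step 2: an injectivity statement.} Let $\Psi$ be the extension by zero of $\psi|_{\tY\setminus B_+}$. We claim that $\Psi\subset\psi$ and that $H^0\sigma_+\Psi\to H^0\sigma_+\psi$ is injective.

Let $\mathbb L$ be the local system of rank one over $\C[[\varepsilon]]$ defined on $U$ by $f^{s_0+\varepsilon}$. For a union $E'$ of components of $E$, let $\cF(E')$ be the extension of $\mathbb L[n]$ by the derived direct image across $E\setminus E'$ and by zero across $E'$. Let $E_{\leq0}$ be the union of the $E_i$ with $N_i\leq0$. By (\ref{signs}) we have morphisms
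\[\cF(E)\longrightarrow\cF(B_+)\longrightarrow\cF(E_{\leq0})\]
of torsion-free perverse sheaves. They become isomorphisms after inverting $\varepsilon$, so they are injective. Beilinson's description of nearby cycles \cite{Be} gives $\psi=\cF(E_{\leq0})/\cF(E)$, and then $\Psi=\cF(B_+)/\cF(E)$.

The derived reduction of $R\sigma_*\cF(B_+)$ modulo $\varepsilon$ is $R\mathrm{pr}_!R(\varphi|_U)_*(\mathbb L/\varepsilon)[n]$. By Step 1 it has no perverse cohomology in negative degrees. So $\pH R\sigma_*\cF(B_+)$ has no $\varepsilon$-torsion, and therefore it injects into $\pH R\sigma_*\cF(E_{\leq0})$. The complex $R\sigma_*\cF(E)$ is the extension by zero of $\mathbb L[n]$ from $U$ to $X$, which is perverse. Dividing by it proves the claim.

\smallskip\noindent\emph{Step 3: the functional equation.} For $K\gg0$, decompose $V^{>0}\cM'/V^K\cM'$ into generalized eigenspaces of $s$. Let $e_k$ be the component of $\delta't^k$ in $\psi$, for $k\geq0$.

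If $a_i+kN_i>0$, then (\ref{euler}) shows that $e\cdot x_i^l\partial_i^l$ is $e$ times a unit of $\C[[\varepsilon]]$, for all $l$. So $e_k$ maps to zero in every quotient of $\psi$ supported on a union of such divisors $E_i$. By (\ref{signs}) this has two consequences. All $e_k$ are sections of $\Psi$, and for $k\geq1$ the section $e_k$ vanishes outside $B_-$.

By hypothesis, $e_0\varepsilon^{m-1}$ lies in $\sum_{k\geq1}e_k\cD_X[\varepsilon]$ inside $H^0\sigma_+\psi$, near $0$. By Step 2 this relation already holds in $H^0\sigma_+\Psi$. Let $\Phi$ be the localization of $\Psi$ along $B_-$. There the $e_k$ with $k\geq1$ vanish, so
\begin{equation}\label{killed}
e_0\,\varepsilon^{m-1}=0\quad\text{in } H^0\sigma_+\Phi .
\end{equation}

\smallskip\noindent\emph{Step 4: the residue.} Put $Y^\circ=\tY\setminus(B_+\cup B_-)$, and mark restrictions to $Y^\circ$ by a circle. All $E_i$ meeting $Y^\circ$ have $N_i>0$, so $\psi^\circ$ is an eigenspace of the nearby cycles of the constant sheaf on $Y^\circ$. Let $M_\bullet$ be the monodromy filtration of $\varepsilon$, centred at $0$. Let $\cW$ be the module supported on $\tW$ whose de Rham complex is, up to shift, $\Omega^\bullet(\log\Sigma)\otimes\cL$.

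Near a point of $\tW\setminus\Sigma$ we have $f=x_1^{N_1}\cdots x_m^{N_m}$. There $e_0$ generates $\psi$, the top graded piece is $\gr^M_{m-1}\psi$, and the Poincar\'e residue identifies this piece with $\cW$. Since $\cW^\circ$ is the full direct image of its restriction to $\tW\setminus\Sigma$, we obtain a morphism $\psi^\circ\to\cW^\circ$ that kills $M_{m-2}\psi^\circ$. Extending by zero across $B_+$ and by direct image across $B_-$ gives $\mathrm{Res}:\Phi\to\cW$.

We have $\mathrm{Res}(e_0)=\omega_W$. Indeed, the two sections agree outside $B_+$. After division by the same unit, both satisfy (\ref{euler}) along $B_+$ with $s=s_0$, so their difference vanishes as in Step 3.

\smallskip\noindent\emph{Step 5: $\omega_W$ vanishes in $H^0\sigma_+\cW$.} For $m=1$ this follows from (\ref{killed}). Assume that $\dim W\leq1$.

Let $\jmath$ be the inclusion of $X\times(\C^{M+1}\setminus0)$ in $X\times\C^{M+1}$, and put $\mathsf T=R\mathrm{pr}_!R\jmath_*$. This functor is left $t$-exact. We have $R\sigma_*\Phi=\mathsf T\cG$ with $\cG=R\varphi_*\psi^\circ$, and $R\sigma_*\cW=\mathsf T(R\varphi_*\cW^\circ)$. The complex $\cG$ is perverse, because nearby cycles commute with $R\varphi_*$ and $\varphi$ is a closed embedding where $f\neq0$. Let $\mathcal K\subset\cG$ be the kernel of $\varepsilon^{m-1}$. By (\ref{killed}) and left exactness, $e_0$ lies in $\pH\mathsf T\mathcal K$.

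We apply Saito's theorem \cite[Proposition 5.3.4]{Sa1}: under a projective direct image, the monodromy filtration on the nearby cycles of a polarizable Hodge module induces the monodromy filtration on each perverse cohomology sheaf. So $\mathcal K\subset M_{m-2}\cG$ lies in the image of $\pH R\varphi_*M_{m-2}\psi^\circ$. Hence $\mathcal K$ maps to zero in $\pH R\varphi_*\cW^\circ$.

If $\varphi$ is finite on $\tW\cap Y^\circ$, then $R\varphi_*\cW^\circ$ is perverse. Otherwise it is supported at one point, and it is a direct sum of shifted skyscraper sheaves. In both cases $\pH\mathsf T(R\varphi_*\cW^\circ)=\pH\mathsf T(\pH R\varphi_*\cW^\circ)$. So $e_0$ maps to zero in $H^0\sigma_+\cW$.

\smallskip
The natural map from $H^0\sigma_+\cW$ to the direct image of the de Rham complex of $\cW$ now gives (E1). Near a general point of $\pi(W)$, the module $H^0\sigma_+\cW$ is the direct image of the Gauss--Manin connection of the fibres of $\tW\to\pi(W)$ in middle degree. This gives (E2).
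\eop

\blk{2}{Roots from Du Val points}
The points in the second case of Lemma \ref{local} can create poles that belong to no component of $D$. The same phenomenon occurs for degenerations of K3 surfaces \cite{HN}.

We recall the following facts from \cite{Loo} and \cite{Sl}. Let $F(x_1,x_2,x_3)$ be a Du Val equation, homogeneous for positive integer weights $w_i$. Then $\kappa=\sum w_i-\deg F$ is positive. The semi-universal deformation is $F_c=F+\sum c_jg_j$, with monomials $g_j$ such that $d_j=\deg F-\deg g_j>0$. It is also semi-universal equivariantly for a reductive group of automorphisms. Its base is the quotient of a Cartan algebra by the Weyl group. On the minimal resolution of $R_c=\{F_c=0\}$, the class of $dx/dF_c$ is a vector of the Cartan algebra lying over $c$. The exceptional curves span the roots orthogonal to this vector. So for $c\neq0$ the singularities of $R_c$ have smaller Milnor number than $F$, and $dx/dF_c$ has a nonzero period over a compact $2$-cycle in the smooth locus of $R_c$.

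\begin{proposition}\label{duval}
Let $n=3$, and let $y\in\pi^{-1}\{0\}$ lie on a single component $D_1$ of $D$, with $a_1\neq0$. If $Z_y$ has a pole at $s_0$, then $b^!_f(s_0)=0$.
\end{proposition}
\pf We argue for any model $Y$ of $X$ that is isomorphic to $X$ over $U$ and has the form $\widehat Y/G$ of Lemma \ref{local}(2) at $y$. We use induction on the Milnor number of $\widehat D=\{u=0\}$.

Let $N$ and $\nu-1$ be the orders of $f$ and $\omega$ along $\widehat D$. As $Z_y$ has a negative pole, $N>0$. We may assume that $u$ is a $G$-eigenfunction and that $f=u^N$. If $\widehat D$ is smooth, then $Z_y$ is a constant multiple of $1/(Ns+\nu)$, and there is nothing to prove.

Otherwise lift the action of $G$ on $\widehat D$ to the cover $(\C^2,0)$ and linearize it. Then $G$ acts diagonally on homogeneous coordinates $x_1,x_2,x_3$ as above. By equivariant versality,
\[\widehat Y=\Bigl\{F(x)+\sum\phi_j(u)g_j(x)=0\Bigr\},\qquad\phi_j(0)=0,\]
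with $G$ acting diagonally on $(x,u)$. Not all $\phi_j$ vanish identically, since $U$ is smooth. Put $\beta=\min_j\ord(\phi_j)/d_j>0$. After replacing $u$ by a root and $G$ by the corresponding abelian extension, $\beta$ is an integer.

Blow up with weights $(\beta w_1,\beta w_2,\beta w_3,1)$ and divide by $G$. Then $Z_y$ is the Euler integral of the local zeta functions over the exceptional divisor. Before division by $G$, this divisor has numerical data $(N,\nu+\beta\kappa)$. Put $s_1=-(\nu+\beta\kappa)/N$.

The surface $\{F=0\}$ is smooth away from the origin. So along the strict transform of $\widehat D$ the new model is locally a finite abelian quotient of a simple normal crossing pair. The poles there are among $-\nu/N$ and $s_1$. The rest of the exceptional divisor lies in the chart $x_i=u^{\beta w_i}x_i'$, where the equation is
\[F(x')+\sum u^{-\beta d_j}\phi_j(u)g_j(x')=0 .\]
Here the fibre $u=0$ is a surface $R_c$ with $c\neq0$. By induction, a negative pole at a point of $R_c/G$ is equal to $s_1$ or is a root of $b^!_f$. It remains to show that $b^!_f(s_1)=0$.

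Take a compact $2$-cycle in the smooth locus of $R_c$ with nonzero period, and move it to the nearby fibres of $u$. We get cycles $\Gamma_t\subset U\cap\{f=t\}$ that shrink to $0\in X$. For a holomorphic function $g$ on $X\times\C$ put $I_g(t)=\int_{\Gamma_t}g\,\omega/df$. This is $t^{-s_1-1}$ times a convergent series in $t^{1/N}$, whose constant term is nonzero for $g=1$. As in \cite{Mal}, we restrict the functional equation to $U$ and integrate over $\Gamma_t$. By Stokes' theorem we obtain
\[b^!_f(-\partial_tt)\,I_1=\sum_j(-\partial_tt)^j\bigl(t\,I_{g^{(j)}}\bigr)\]
for finitely many holomorphic functions $g^{(j)}$. The coefficient of $t^{-s_1-1}$ gives $b^!_f(s_1)=0$.
\eop

\sect{5. The monodromy conjecture for meromorphic germs in three variables}

\begin{conjecture}{\rm\cite{GVL}}\label{conj}
For every pole $s_0$ of $Z_{top,f}$, the number $e^{2\pi is_0}$ is a monodromy eigenvalue of $f$ at a point of $P^{-1}\{0\}$ close to the origin.
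\end{conjecture}

\begin{theorem}\label{main}
Let $f=P/Q$ be a meromorphic germ on $(\C^n,0)$, and let $s_0$ be a pole of $Z_{top,f}(s)$ of order $m$. If $n\leq3$ or $m\geq n-1$, then $(s-s_0)^m$ divides $b^!_f(s)$. In particular $b^!_f(s)\,Z_{top,f}(s)$ is a polynomial when $n\leq3$.
\end{theorem}
\pf Suppose first that $m\geq n-1$, and take the stratum $W$ of Lemma \ref{high}, of codimension at least $m$. It is not exact. For the first two kinds (E2) fails, and for the third kind Lemma \ref{curve} would make the sum in Lemma \ref{high} vanish. So Proposition \ref{strata} gives the result.

The only remaining case is $n=3$ and $m=1$. We assume that $b^!_f(s_0)\neq0$ and show that the residue of $Z$ at $s_0$ is zero. By Proposition \ref{strata}, all critical strata of $Y$ are exact. In particular none of them is a point. If $y$ lies on no critical surface, then $Z_y$ is regular at $s_0$, by Lemma \ref{local} and Proposition \ref{duval}.

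Let $C\subset D_1\cap D_2$ be a critical curve. By (E2) and Lemmas \ref{curve} and \ref{local}, it is a projective line in $\pi^{-1}\{0\}$, along which $(Y,D)$ has simple normal crossings. It meets exactly two more components $D_3$ and $D_4$, with $a_3=-a_4=\alpha\neq0$. Since $\sum a_i(s)D_i\cdot C=(K_Y+D)\cdot C=0$ for all $s$, we find
\[\int_CZ_y\,d\chi=\frac1{a_1(s)a_2(s)}\Bigl(\frac1{a_3(s)}+\frac1{a_4(s)}\Bigr)
=-\frac1{a_3(s)a_4(s)}\Bigl(\frac{D_2\cdot C}{a_1(s)}+\frac{D_1\cdot C}{a_2(s)}\Bigr).\]
Here $D_2\cdot C$ is the self-intersection of $C$ on $D_1$, and $D_1\cdot C$ is its self-intersection on $D_2$. Distinct critical curves are disjoint. So the residue of $Z$ at $s_0$ is $\sum_Wr(W)/N_W$, where $W$ runs over the critical surfaces and
\[r(W)=\int_{W'}\bigl(a_W(s)Z_y(s)\bigr)\big|_{s=s_0}\,d\chi+\sum_{C\subset W}\frac{C^2}{\alpha(C)^2}.\]
The last sum is over the critical curves in $W$, with exponents $\pm\alpha(C)$, and $W'$ is their complement in $W\cap\pi^{-1}\{0\}$.

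Fix $W=D_1$, and let $\mu:S\to W$ be the resolution of Proposition \ref{surface}. We compare $r(W)$ with $e(S_0)$.

Let $y\in W'$ lie on $D_1,\dots,D_k$, and regard $a_1,\dots,a_k$ as independent variables. Compute $Z_y$ on a resolution that is an isomorphism over the simple normal crossing locus of $(Y,D)$. Its exceptional divisors have positive log discrepancy, so only the strict transform of $W$ gives a pole along $a_1=0$. Thus $(a_1Z_y)|_{a_1=0}$ is the sum (\ref{esum}) over the fibre above $y$ in a log resolution of $W$. For general $a_2,\dots,a_k$ we can compute this sum on $S$. Letting these variables tend to their true values, which are nonzero, we obtain $e(\mu^{-1}\{y\})$.

For a critical curve $C\subset W$, deform the exponents of $C$ and of its two neighbours on $W$ subject to the adjunction relation, and pull back to $S$. By (\ref{zero}) and invariance under blow-ups, the limit gives $e(\mu^{-1}C)=C^2/\alpha(C)^2$.

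Adding up, we get $r(W)=e(S_0)$, which is zero by Proposition \ref{surface}. So the residue of $Z$ at $s_0$ vanishes, contrary to the assumption that $s_0$ is a simple pole.
\eop

\begin{corollary}
Conjecture \ref{conj} holds for all meromorphic germs in at most three variables, and for the poles of order at least $n-1$ in $n$ variables. In these cases the following statements hold as well.
\begin{enumerate}
\item If $s_0$ is a pole of order $m$ and $\lambda=e^{2\pi is_0}$, then $\mathsf N^{m-1}\neq0$ on $\cP_\lambda$.
\item Let $s_1,\dots,s_l$ be distinct poles, of orders $m_1,\dots,m_l$, that give the same $\lambda$. Suppose that $\lambda$ is not a monodromy eigenvalue at any point near $0$ other than $0$. Then $\lambda$ has multiplicity at least $m_1+\cdots+m_l$ on $H^{n-1}(M_0,\C)$, and it has a Jordan block of size at least $\max m_j$.
\end{enumerate}
\end{corollary}
\pf Combine Theorem \ref{main} with Proposition \ref{mon}. In the second statement $\cP_\lambda$ is supported at $0$, so it is the generalized $\lambda$-eigenspace of $H^{n-1}(M_0,\C)$.
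\eop

\end{document}
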